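\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{notation}{Notation}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\P{\mathbb P}\def\E{\mathbb E}
\def\L{\Lambda}\def\eps{\varepsilon}\def\lr{\leftrightarrow}
\def\F{\mathcal F}\def\G{\mathcal G}\def\Rg{\mathcal R}\def\Nb{\mathcal N}

\begin{document}
\title{\bf Slab Percolation for Monochromatic Random Waves\\ and Isotropic Gaussian Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the excursion sets of smooth isotropic Gaussian fields on $\R^d$, $d\ge3$, whose covariance decays at some polynomial rate and may change sign. The principal example is the monochromatic random wave, for which neither the FKG inequality nor finite energy is available. We prove the Grimmett--Marstrand theorem for all such fields: at every supercritical level, the excursion set percolates in a sufficiently thick two-dimensional slab. We deduce that at every level at most one unbounded component survives a small rise of the level. In particular, at all but countably many levels there is at most one unbounded component.
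\end{abstract}

\section{Introduction}
Let $f$ be a centred stationary Gaussian field on $\R^d$, $d\ge3$, with covariance $\kappa(x)=\E f(0)f(x)$. The excursion set $\{f>\ell\}$ shrinks as the level $\ell$ rises. For $D\subset\R^d$, let $\ell_c(D)$ be the supremum of the levels at which $\{f>\ell\}\cap D$ has an unbounded component with positive probability, and put $\ell_c=\ell_c(\R^d)$. Two basic questions concern the supercritical regime $\ell<\ell_c$. Does percolation already occur in a thick slab? Is the unbounded component unique?

We assume throughout that
\begin{equation}\label{A}
\kappa\text{ is smooth and radial},\quad \kappa(0)=1,\quad |\kappa(x)|\le C(1+|x|)^{-\alpha}\ \text{ for some }\alpha\in(0,2].
\end{equation}
This includes the monochromatic random wave, described in Section \ref{models}. For $H\ge1$ define the sector of a slab
\[W_H=\{x:\ x_1\ge|x_2|-2H,\ \ |x_i|\le H\text{ for }i\ge3\}.\]
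Call a component of $\{f>\ell\}$ \emph{robust} if it contains an unbounded component of $\{f>\ell'\}$ for some $\ell'>\ell$. Our results are as follows.

\begin{theorem}\label{slab}
Under \eqref{A},
\[\lim_{H\to\infty}\ell_c\big(\R^2\times[-H,H]^{d-2}\big)=\ell_c .\]
More precisely, a.s. the following holds for all $\ell<\ell'$. If the origin lies in an unbounded component of $\{f>\ell'\}$, then for some $H$ it lies in an unbounded component of $\{f>\ell\}\cap W_H$.
\end{theorem}

\begin{theorem}\label{uniq}
Under \eqref{A}, for every $\ell$ the set $\{f>\ell\}$ a.s. has at most one robust component. For every $\ell$ outside a deterministic countable set, each of $\{f>\ell\}$ and $\{f=\ell\}$ a.s. has at most one unbounded component.
\end{theorem}

Theorem \ref{slab} has no exceptional levels. In Theorem \ref{uniq} we do not know whether the exceptional set is empty. At a prescribed level, such as $\ell=0$, we prove uniqueness only among robust components.

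For Bernoulli percolation the slab theorem is due to Grimmett and Marstrand \cite{GM}, and a new proof appears in \cite{DERST}. For the discrete Gaussian free field it follows from \cite{DGRS}. Severo \cite{Se1} proved it for smooth fields with $\kappa=q*q$, where $q\ge0$ has lattice symmetries and decays with exponent greater than $d$. He also obtained exponential estimates, which we do not address, and he asked for a similar result for the monochromatic wave. Muirhead \cite{Mu1} treated subcritical sharpness for a class of strongly correlated fields, and also listed the monochromatic wave as open. For that field the planar critical level is zero \cite{MRV}, and $\ell_c$ is finite in every dimension \cite{Mu2}. Uniqueness at every level was proved by Severo \cite{Se2} when the spectral density is bounded below near the origin. That hypothesis excludes the monochromatic wave, whose case is left open there.

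The proof of Grimmett and Marstrand joins paths by means of positive association and by opening finitely many sites. We use neither. We first replace $f$, in a large box, by a field of finite range. A decision tree argument then shows that every long connection passes through points whose position can be predicted in advance. The field around such a point is typical. Using two of these points, we show that a long component of small volume could be resampled without destroying the connection it provides. Isotropy makes this impossible, unless the component is attached to a nearly macroscopic one. Finally, a nearly macroscopic component can be continued in a prescribed direction.

Theorem \ref{uniq} follows the scheme of Burton and Keane \cite{BK}, with Cameron--Martin shifts as in \cite{Se2}. A nonzero shift of a monochromatic wave oscillates and decays slowly, so it may cut the paths it is meant to join. Theorem \ref{slab} places those paths in a cone, and there the shift can be controlled.

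\subsection{Connection levels}
\begin{notation}
We write $x\lr_a A$ in $D$ if a path in $D$ on which the field exceeds $a$ joins $x$ to $A$. The set of points so joined to $x$ is $C_a(x;D)$. We put
\[T(x,A;D)=\sup\{a:\ x\lr_aA\text{ in }D\},\qquad T(x,\infty;D)=\sup\{a:\ C_a(x;D)\text{ is unbounded}\},\]
and omit $D$ when it is the whole space. The volume of a set $A$ is $|A|$.
\end{notation}
The functional $T(x,A;D)$ is increasing in the field, and is $1$-Lipschitz for the supremum norm.

\section{The Models}\label{models}
\subsection{The monochromatic wave}
The monochromatic random wave is the field whose spectral measure is uniform on the unit sphere. It solves $\Delta f+f=0$. Its covariance oscillates and satisfies $|\kappa(x)|\le C(1+|x|)^{-(d-1)/2}$. Other fields satisfying \eqref{A} are the Bargmann--Fock field, the fields with uniform spectral measure on an annulus, and the Cauchy fields with any positive exponent. Since $\kappa\to0$, every field satisfying \eqref{A} is mixing.

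\subsection{A field of finite range}
\begin{notation}
Let $N$ be large, and set
\[\L=e^{N^{0.1}},\quad G=e^{N^{0.15}},\quad p=e^{-N^{0.4}},\quad \eps=e^{-N^{0.45}},\quad \delta=N^{-0.01},\quad w=\L^{-1}.\]
Each of $N,\L,G,p^{-1},\eps^{-1},e^N$ eventually exceeds every fixed power of its predecessor. Constants $c,C$ do not depend on $N$, on levels, or on positions. An event is \emph{negligible} if its probability is at most $e^{-c\L}$. A union of $\exp(N^C)$ negligible events is negligible.
\end{notation}

Fix $k\in\{2,d\}$ and $1\le H\le\L$, and let $X=\R^k\times[-H,H]^{d-k}$. Thus $X=\R^d$ when $k=d$. We call the first $k$ coordinates horizontal and write $\|x\|$ for their Euclidean norm. Put $B(x,r)=\{y\in X:\|y-x\|\le r\}$ and $\partial B(x,r)=\{y\in X:\|y-x\|=r\}$. A \emph{block} is the product of a cube of the grid $\L\Z^k$ with $\R^{d-k}$. The $\L$-neighbourhood of a block $Q$ is $Q^+$.

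Let $\chi\ge0$ be smooth, radial and supported in the unit ball, with $\int\chi^2=1$. Put $\chi_\L=\L^{-d/2}\chi(\cdot/\L)$. Take independent centred Gaussian fields $g_Q$ with covariances
\[\kappa(x-y)\int_Q\chi_\L(x-u)\chi_\L(y-u)\,du,\]
and let $g=\sum_Qg_Q$. Each $g_Q$ vanishes outside $Q^+$. The field $g$ is smooth, stationary and isotropic. Its covariance $\kappa_\L=\kappa\cdot(\chi_\L*\chi_\L)$ satisfies
\begin{equation}\label{cov}
\kappa_\L(0)=1,\qquad \sup|\kappa-\kappa_\L|\le C\L^{-\alpha}.
\end{equation}
Its spectral density is positive almost everywhere, so its law has full support in $C(D)$ for every compact $D$. Uniformly in $N$, its derivatives have bounded variances and its gradient is non-degenerate. We say that an event depends on certain blocks if it is determined by the corresponding $g_Q$.

Let $\Rg$ be the event that $|g|,|\nabla g|\le\L$ on the region under consideration, which will always have diameter at most $\exp(N^{21})$. Its complement is negligible. A \emph{net} is a $\L^{-2}$-dense subset with at most $\L^C$ points per block. On $\Rg$, moving to a nearest net point, or thickening a path by $\L^{-2}$, costs at most $w$ in level. We fix a $\L\Z^k$-periodic net $\Gamma$ of $X$.

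\section{Finite-range approximation and the critical level}
The following statement about $g$ is proved in Section \ref{long}. Here we deduce Theorem \ref{slab} from it.

\begin{theorem}\label{tube}
Let $x\in X$ and $a_0\in\R$. Outside a negligible event, if $x\lr_{a_0}\partial B(x,e^{2N})$ in $X$ for the field $g$, then $x\lr_{a_0-8\delta}\{y_1=x_1+\exp(N^{20})\}$ in the tube
\[\{y\in X:\ y_1\ge x_1-e^{3N},\ \ |y_i-x_i|\le e^{3N}\text{ for }2\le i\le k\}.\]
\end{theorem}

We pass between $f$ and $g$ by comparing expectations. The method is Gaussian interpolation with smoothed maxima, as in \cite{Ch,CCK}. It applies because connection levels can be computed in logarithmic depth.

\begin{proposition}\label{compare}
Let $R\ge2$ be an integer. Let $D\subset[-R,R]^d$ be a connected union of unit lattice cubes containing $0$, and let $A\subset D$ be a nonempty union of their faces. Then $F=T(0,A;D)$ satisfies
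\[|\E F(f)-\E F(g)|\le C\L^{-\alpha/2}(\log R)^{3/2}+CR^{-1/2}.\]
\end{proposition}
\begin{proof}
Replace $D$ by the grid $D\cap R^{-1}\Z^d$. The expected maximum of either gradient on $D$ is $O(\sqrt{\log R})$, so this changes the expectations by at most $CR^{-1/2}$. Let $T_i(u,v)$ be the best level of a grid path from $u$ to $v$ with at most $2^i$ steps, when there is such a path. Then
\[T_{i+1}(u,v)=\max_z\min\{T_i(u,z),T_i(z,v)\}.\]
So $F$ is a composition of $O(\log R)$ layers of maxima and minima, each with at most $R^C$ arguments.

Replace each maximum by $\beta^{-1}\log\sum_je^{\beta F_j}$, and each minimum by the same expression with $-\beta$. The resulting function $F_\beta$ is within $C(\log R)^2/\beta$ of $F$. Every gradient in the composition is a probability vector. Hence each layer adds at most $2\beta$ to the sum of the absolute values of the Hessian entries. Gaussian interpolation and \eqref{cov} give $|\E F_\beta(f)-\E F_\beta(g)|\le C\L^{-\alpha}\beta\log R$. Now optimize over $\beta$.
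\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{slab}}]
Take $N_0$ large and $H=\lceil e^{3N_0}\rceil$. Let $R_{j+1}$ be the largest even integer not exceeding $\exp(N_j^{20})$, and let $N_{j+1}=\frac14\log R_{j+1}$. Then $H\le\exp(N_j^{0.1})$ for $j\ge1$. Define subsets of $W_H$ by
\[\Omega_1=[-H,R_1]\times[-H,H]^{d-1},\qquad
\Omega_{j+1}=\Omega_j\cup\Big([\tfrac{R_j}2,R_{j+1}]\times[-\tfrac{R_j}2,\tfrac{R_j}2]\times[-H,H]^{d-2}\Big).\]
Let $F_0$ be the connection level from $0$ to the boundary of $[-H,H]^d$, and let $F_j=T(0,\{y_1=R_j\};\Omega_j)$ for $j\ge1$.

Let $g$ be the field with parameter $N=N_j$. We claim that $F_{j+1}(g)\ge F_j(g)-9\delta$ outside a negligible event. For $j=0$, apply Theorem \ref{tube} with $k=d$ and $x=0$. For $j\ge1$, apply it with $k=2$ to all points of a net of $\Omega_j\cap\{y_1=R_j\}$. Their tubes, stopped at $y_1=R_{j+1}$, lie in $\Omega_{j+1}$, because $e^{3N_j}=R_j^{3/4}$. In both cases take a union bound over $a_0\in w\Z\cap[-2\L,2\L]$.

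Take expectations, and apply Proposition \ref{compare} to $F_j$ and $F_{j+1}$ with $R=R_{j+1}$. This gives
\[\E F_{j+1}(f)\ge\E F_j(f)-12N_j^{-0.01}.\]
For the field $f$, the quantities $F_j'=T(0,\{y_1=R_j\};W_H)$ decrease in $j$ and satisfy $F_j\le F_j'\le F_0$. Their limit is at most $T(0,\infty;W_H)$, while $F_0\ge T(0,\infty)$. By monotone convergence,
\[\E\big[T(0,\infty)-T(0,\infty;W_H)\big]\le12\sum_{j\ge0}N_j^{-0.01}.\]
The right side tends to $0$ as $N_0\to\infty$. Since $W_H$ increases with $H$, we get $T(0,\infty;W_H)\uparrow T(0,\infty)$ a.s. This is the second assertion. If $\ell<\ell_c$ then $\P(T(0,\infty)>\ell)>0$, so the first assertion follows.
\end{proof}

\section{Long connections for the finite-range field}\label{long}
In this section all connections refer to $g$ and take place in $X$. We write
\[V_a(x,r)=|C_a(x;B(x,r))|.\]
We prove four estimates, and combine them by an induction on volume in Section \ref{induct}.

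\subsection{Resampling an explored set}
A Lipschitz function on a separable Banach space is G\^ateaux differentiable almost everywhere for each Gaussian measure of full support \cite{Ph}. So an increasing Lipschitz functional $\Psi$ on $C(D)$ a.s. has a derivative at $g$. This derivative is a positive measure $\mu_\Psi$, of mass at most the Lipschitz constant.

Declare some blocks \emph{frozen}, and let $\G$ be the $\sigma$-algebra they generate. An \emph{algorithm} knows $\G$ and queries other blocks one at a time, choosing each from the earlier answers. Let $S$ be the set of blocks it queries. Let $g^S$ be obtained from $g$ by replacing these blocks with independent copies. The next proposition is the argument of O'Donnell, Saks, Schramm and Servedio \cite{OSSS}, in the form we need.

\begin{proposition}\label{osss}
Given $\G$, the field $g^S$ has the law of $g$ and is independent of the queries and answers. Let $\Phi=(\Phi_1,\dots,\Phi_n)$ be functionals with
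$0\le\Phi_i(u')-\Phi_i(u)\le\Psi(u')-\Psi(u)$ whenever $u\le u'$, where $\Psi$ is Lipschitz. Then
\[\E\big[\|\Phi(g)-\Phi(g^S)\|_\infty\mid\G\big]\le\pi\sum_Q\P(Q\in S\mid\G)\,\E[\mu_\Psi(Q^+)\mid\G].\]
The pair $(\Phi,\Psi)$ may be chosen $\G$-measurably from a countable family.
\end{proposition}
\begin{proof}
Work conditionally on $\G$. Given the answers, the unqueried blocks keep their original law. This gives the first assertion.

Suppose that only one block $Q$ is replaced, by $g_Q'$. Interpolate by $g_\theta=g-g_Q+g_Q\cos\theta+g_Q'\sin\theta$, for $0\le\theta\le\pi/2$. The speed of $\theta\mapsto\Phi(g_\theta)$ is at most $2\int|\dot g_\theta|\,d\mu_\Psi$, with $\mu_\Psi$ evaluated at $g_\theta$. The field $g_\theta$ has the law of $g$. The field $\dot g_\theta$ is independent of it, vanishes outside $Q^+$, and has variance at most $1$. So the expected change of $\Phi$ is at most $\pi\E\mu_\Psi(Q^+)$.

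Now let $g^{(i)}$ be $g$ with the first $i$ queried blocks replaced. Condition on the first $i-1$ answers, and suppose that they lead to the query $Q$. Then $g^{(i-1)}$ has the law of $g$, and $g^{(i)}$ is obtained from it by resampling $Q$. Sum over $i$ and $Q$.
\end{proof}

The component $C_a(x;D)$ can be explored outwards from $x$, one grid cube at a time. This determines the component and the values of $g$ on it. It queries only blocks within distance $C\L$ of $x$ or of the component.

\subsection{Predictable points on long connections}
A long path may favour unusual parts of the field. The next result shows that it is nevertheless attached to a typical point. Averaging over the position from which an exploration starts goes back to \cite{DRT}.

\begin{proposition}\label{hub}
There are $\lambda=\L^{-C_1}$ and $K=\L^{C_2}\ge\L^5$ with the following property. Let $t\ge e^N$, let $D\subset X$ be compact and convex with diameter at most $e^{3N}$, and let $x\in D$. There are random points $Z_1,\dots,Z_J$, where $J\le K$, possibly undefined. They take finitely many values in $D\cap\{y_1\ge x_1+t\}$, and depend only on blocks $Q$ with $Q^+\cap D\ne\emptyset$.

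Let $E(z)$, $z\in D$, be any events of probability at most $\lambda/2$, with $E(z)$ depending only on blocks meeting $B(z,t/2)$. Outside a negligible event, $x\lr_a\{y_1=x_1+Kt\}$ in $D$ implies that for some $j$,
\[x\lr_{a-3w}Z_j\text{ in }D\quad\text{and}\quad E(Z_j)\text{ fails}.\]
The same holds for the other horizontal coordinate directions and their opposites.
\end{proposition}
\begin{proof}
\emph{One attempt.} Fix $\sigma\ge x_1$, and put $M=\lceil\L^5\rceil$ and $D'=D\cap\{y_1\le\sigma+Mt\}$. Fix a net of $D'$. Let $\F_i$ be generated by the blocks contained in $\{y_1\le\sigma+it\}$, for $0\le i\le M-3$. Say that a net point $z$ is \emph{predicted at time $i$} if $z_1\ge\sigma+(i+1)t$ and
\[\P(x\lr_{a-3w}z\text{ in }D'\mid\F_i)\ge\lambda.\]
We claim that the event
\begin{equation}\label{nopred}
\{x\lr_a\{y_1=\sigma+Mt\}\text{ in }D',\text{ and no point is ever predicted}\}
\end{equation}
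is negligible.

Let $A_i$ be the event that, at all times $i'\le i$, no point is predicted and $\P(\Rg^c\mid\F_{i'})\le\lambda$. By Doob's inequality, failure of the second condition is negligible. Fix a net point $y$ with $y_1\ge\sigma+Mt-1$, and put $T=T(x,y;D')$. It suffices to show that $\{T>a-w\}\cap A_{M-3}$ is negligible.

Let $F_j=\varphi_j(T)$, where $\varphi_j$ rises smoothly from $0$ to $1$ on the interval
\[[a-w-(j+1)\L^{-2},\ a-w-j\L^{-2}]\]
and $\varphi_j'\le2\L^2$. Then $\mu_{F_j}\le2\L^2F_{j+1}\mu_T$.

Freeze the blocks of $\F_i$ and explore $C_{a-2w}(x;D')$. This determines $F_j$ for $j+1\le\L$. On $A_i$ we have $\P(F_j>0\mid\F_i)\le\frac12$, since $y$ is not predicted. Therefore
\[\E[F_j\mid\F_i]\le2\,\E\big[|F_j(g)-F_j(g^S)|\mid\F_i\big].\]
Let $\Sigma_i=\{\sigma+(i-1)t\le y_1\le\sigma+(i+2)t\}$. On $A_i$, an unfrozen block with $Q^+\not\subset\Sigma_i$ is queried with conditional probability at most $\L^C\lambda$. Indeed, on $\Rg$ such a query joins $x$ at level $a-3w$ to one of $\L^C$ unpredicted net points. Choose $C_1$ so that $\L^C\lambda\le\L^{-3}$. Proposition \ref{osss} gives
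\[\E[F_j;A_i]\le C\L^2\,\E\big[F_{j+1}\,(\mu_T(\Sigma_i)+\L^{-3});A_i\big].\]
The events $A_i$ decrease, and $\sum_i\mu_T(\Sigma_i)\le4$. Averaging over $m=\lceil\L^3\rceil$ consecutive times gives
\[\E[F_j;A_{i+m}]\le\tfrac12\E[F_{j+1};A_i].\]
After $\lfloor\L\rfloor$ iterations, $\E[F_0;A_{M-3}]\le2^{-\lfloor\L\rfloor}$. This proves the claim.

\emph{Repeated attempts.} Make $J=\lceil\L/\lambda\rceil$ attempts, the $j$-th with $\sigma=x_1+(j-1)(M+2)t$. Choose $C_2$ so that $K\ge J(M+2)$. Let $Z_j$ be a point predicted at the earliest time in attempt $j$, chosen by a fixed rule.

At that time, $E(Z_j)$ depends on blocks not yet seen. So with conditional probability at least $\lambda/2$, the point $Z_j$ is joined to $x$ in $D'$ at level $a-3w$ and $E(Z_j)$ fails. The outcome is known before the next attempt starts. Hence the probability that all $Z_j$ are defined and all attempts fail is at most $(1-\lambda/2)^J\le e^{-\L/2}$. If the long connection occurs and some $Z_j$ is undefined, then an event \eqref{nopred} occurs.
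\end{proof}

\subsection{A two-point estimate for small components}
This is the only step in the proof of Theorem \ref{tube} that uses continuous rotations.

\begin{proposition}\label{two}
Let $e^N\le\rho\le e^{2N}$ and $\rho/\L\le\|y-z\|\le\rho$. For every level $a$,
\[\P\big(z\lr_ay\text{ in }B(z,\rho),\ \ V_{a-w}(z,4\rho)\le\L p\rho^k\big)\le p^{1/7}.\]
\end{proposition}
\begin{proof}
Let $q$ be the probability that this event occurs and $|\nabla g|\le\L$ on $B(z,4\rho)$. Let $y',y''$ be the images of $y$ under independent uniform horizontal rotations about $z$. By isotropy and Jensen's inequality, the same event holds for both $y'$ and $y''$ with probability at least $q^2$. Recentring at $y'$ gives $q^2\le\E\tau(y''-y')$. Here, for $v\in\R^k$, $\tau(v)$ is the probability that
\[y\lr_ay+v\text{ in }B(y,2\rho),\qquad V_{a-w}(y,3\rho)\le\L p\rho^k,\qquad|\nabla g|\le\L\text{ on }B(y,3\rho).\]
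Thickening a horizontal section of the component by $\L^{-2}$ shows that $\int\tau\le\L^Cp\rho^k$.

The vector $(y''-y')/\|y-z\|$ has density $c|v|^{-1}(4-|v|^2)^{(k-3)/2}$ on $\{|v|<2\}$, which lies in $L^{3/2}(\R^k)$. Since $\tau^3\le\tau$, H\"older's inequality gives $q^2\le(\L^Cp)^{1/3}$. Add the negligible probability that the gradient bound fails.
\end{proof}

\subsection{Continuing a large component}
\subsubsection{Connection levels are almost local}
Let $\square(y,u)\subset X$ be the box whose horizontal projection is the cube of side $u$ centred at $y$. Let $e^N\le\rho\le e^{2N}$, and let $I$ be $[4\rho,8\rho]$ or $[8\rho,16\rho]$. For $z,z'\in B(y,\rho)$ put
\[\overline T_I(z,z')=\frac1{|I|}\int_IT(z,z';\square(y,u))\,du.\]
The idea that a connection level concentrates because its saddle point is delocalized is from \cite{MRV}.

\begin{proposition}\label{local}
There is a random variable $m_I(z,z')$, depending only on blocks within distance $\sqrt\rho$ of $z$ or $z'$, such that $\P(|\overline T_I(z,z')-m_I(z,z')|>\delta)\le\eps$.
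\end{proposition}
\begin{proof}
We use standard Morse theory for Gaussian fields; see \cite{AT,MRV}. For a fixed box, a.s. the restrictions of $g$ to its open faces of all dimensions have finitely many critical points. These are non-degenerate and have distinct values. The level $T(z,z';\square)$ is attained at exactly one point $\xi$ among these and $z,z'$, and its derivative is the Dirac mass at $\xi$. If $\xi\ne z,z'$, then $\xi$ lies in the closures of the two distinct components of $\{g>g(\xi)\}\cap\square$ containing $z$ and $z'$.

Put $t=\rho^{1/4}$. Call $\xi$ a \emph{two-arm point} if it lies in the closures of two distinct components of $\{g>g(\xi)\}\cap B(\xi,t)$, both reaching $\partial B(\xi,t)$. Consider a box of horizontal side $t/k$. As the level falls, each two-arm point inside it merges two components that meet its lateral boundary. Each such component contains a local maximum of $g$ on that boundary. So the number of two-arm points in the box is at most the number of these maxima, whose mean is at most $\L^Ct^{k-1}$ by the Kac--Rice formula. By stationarity,
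\begin{equation}\label{arm}
\P(Q^+\text{ contains a two-arm point})\le\L^C/t .
\end{equation}

Write $\overline T=\overline T_I(z,z')$ and $\mu=\mu_{\overline T}$, a probability measure. Choose $t_1\in[\sqrt\rho/4,\sqrt\rho/2]$ such that the shell of points whose distance to $\{z,z'\}$ is within $3t$ of $t_1$ has expected $\mu$-mass at most $C\rho^{-1/4}$. Let $\G$ be generated by the blocks within distance $t_1$ of $\{z,z'\}$. Let $Q$ be another block, with $Q^+$ not contained in the shell. Then
\[\mu(Q^+)\le Ct/\rho+\mathbf 1\{Q^+\text{ contains a two-arm point}\}.\]
The first term accounts for those $u$ for which $Q^+$ is within $t$ of the lateral boundary of $\square(y,u)$. The indicator is independent of $\G$. By \eqref{arm} and Markov's inequality, with probability at least $1-\rho^{-c}$,
\begin{equation}\label{deloc}
\E[\mu(Q^+)\mid\G]\le\rho^{-1/10}\quad\text{for all unfrozen }Q.
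\end{equation}

Work conditionally on $\G$, assuming \eqref{deloc}. The Gaussian form of Talagrand's inequality \cite{Ta,CL} states that
\[\operatorname{Var}F\le C\sum_Q\frac{a_Q^2}{1+\log(a_Q/b_Q)},\]
where $a_Q$ and $b_Q$ are the $L^2$ and $L^1$ norms of the Cameron--Martin gradient of $F$ in the block $Q$, and $C$ is universal. For $F=\varphi(\overline T)$ this gradient has length at most $|\varphi'(\overline T)|\mu(Q^+)$. Split the sum according to whether $a_Q\ge\rho^{1/40}b_Q$. This gives
\[\operatorname{Var}\varphi(\overline T)\le\frac CN\,\E\varphi'(\overline T)^2+C\rho^{-1/20}\|\varphi'\|_\infty^2 .\]
Let $m_I$ be the conditional median of $\overline T$, and let $u=A/\sqrt N$ with $A$ a large constant. Take $\varphi$ rising from $0$ to $1$ on $[m_I+ju,m_I+(j+1)u]$, where $j\ge0$. Then $\E\varphi(\overline T)^2\le2\operatorname{Var}\varphi(\overline T)$, so
\[\P(\overline T>m_I+(j+1)u)\le\tfrac12\P(\overline T>m_I+ju)+\rho^{-c}.\]
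Iterate, and treat the lower tail in the same way. The resulting bound $Ce^{-c\delta\sqrt N}+C\rho^{-c}$ is smaller than $\eps$.
\end{proof}

\subsubsection{A block construction}
\begin{proposition}\label{anchor}
Let $e^N\le\rho\le e^{2N}$, $y\in X$ and $b\in\R$. There is an event $\mathcal A(y,\rho)$, depending only on blocks meeting $B(y,\L^2\rho)$, with the following properties.
\begin{itemize}
\item[(i)] $\P\big(V_b(y,\rho)\ge p^2\rho^k,\ \mathcal A(y,\rho)\text{ fails}\big)\le p$.
\item[(ii)] Outside a negligible event, $\mathcal A(y,\rho)$ implies $y\lr_{b-4\delta}\{z_1=y_1+2\exp(N^{20})\}$ in
\[\{z\in X:\ z_1\ge y_1-\L^2\rho,\ \ |z_i-y_i|\le\L^2\rho\text{ for }2\le i\le k\}.\]
\end{itemize}
\end{proposition}
\begin{proof}
In this proof, volumes are divided by $|B(y,\rho)|$. Let $\omega_z$ be the list of the $g_Q$ for blocks within distance $\sqrt\rho$ of $z$. A \emph{marked point} is a pair $(z,\omega)$, where $\omega$ is a possible value of $\omega_z$. Let $\nu$ be normalized volume times the law of $\omega_z$. Shifts by $\L\Z^k$ preserve $\nu$. Marks at distance more than $3\sqrt\rho$ are independent. Ignoring closer pairs changes each average below by $O(\eps)$.

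Let $\overline T,m$ correspond to $I=[4\rho,8\rho]$, and let $\overline T',m'$ correspond to $I=[8\rho,16\rho]$. We regard $m$ and $m'$ as functions of two marked points.

\emph{A set of mutually connected marked points.} Define the $\omega_y$-measurable set
\[\Nb=\{(z,\omega):\ z\in B(y,\rho),\ m((y,\omega_y),(z,\omega))>b-\delta\}.\]
For $v\in\L\Z^k$ put $Y_v=\{z:(z,\omega_z)\in\Nb+v\}$. Call $\omega_y$ \emph{regular} if
\[\nu(\Nb)\ge p^5\quad\text{and}\quad\nu^{\otimes2}\{(u,u')\in\Nb^2:m'(u,u')\le b-3\delta\}\le\sqrt\eps .\]
We have $\overline T'(z,z')\ge\min\{\overline T(y,z),\overline T(y,z')\}$. So by Proposition \ref{local} the second measure has mean at most $C\eps$, and the second condition fails with probability at most $C\sqrt\eps$.

With probability at least $1-\sqrt\eps$,
\begin{equation}\label{most}
|\overline T(y,z)-m(y,z)|\le\delta\quad\text{for all }z\in B(y,\rho)\text{ outside a set of volume }\sqrt\eps.
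\end{equation}
If also $V_b(y,\rho)\ge p^2\rho^k$, then $Y_0$ has volume at least $p^3$. Given $\omega_y$, this volume has mean $\nu(\Nb)+O(\eps)$. By Markov's inequality,
\begin{equation}\label{reg}
\P\big(V_b(y,\rho)\ge p^2\rho^k,\ \omega_y\text{ is not regular}\big)\le3p^2.
\end{equation}

\emph{Overlapping translates.} Fix $v_0\in\L\Z\cap[p^6\rho/2,p^6\rho]$, and let $\omega_y$ be regular. For $i=1,2$, the sets $\Nb+jv_0e_i$ with $0\le j\le p^{-6}$ have measure at least $p^5$ and lie in a set of bounded measure. By Cauchy--Schwarz, two of them overlap in measure at least $cp^{10}$. Thus there is a positive multiple $v_i$ of $v_0e_i$ with
\[|v_i|\le\rho,\qquad \nu(\Nb\cap(\Nb+v_i))\ge cp^{10}.\]
Call a site $v\in\Z v_1+\Z v_2$ \emph{good} if both of the following hold.
\begin{itemize}
\item The pairs in $Y_v\times Y_v$ that are not joined at level $b-4\delta$ in $\square(y+v,16\rho)$ have measure at most $\eps^{1/4}$.
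\item $Y_v\cap Y_{v+v_i}$ has volume at least $p^{11}$, for $i=1,2$.
\end{itemize}
At a good site, one component $\mathcal C_v$ of $\{g>b-4\delta\}\cap\square(y+v,16\rho)$ contains all of $Y_v$ except for volume $\eps^{1/4}p^{-11}<p^{11}/3$. Hence the components $\mathcal C_v$ of neighbouring good sites intersect.

Let $\mathcal E_v$ be the event that the shifts by $v$ of $\overline T'$ and $m'$ differ by more than $\delta$ on a set of pairs of measure greater than $\sqrt\eps$. Then $\P(\mathcal E_v)\le\sqrt\eps$, and $\mathcal E_v$ is independent of $\omega_y$ when $|v|>20\rho$. For regular $\omega_y$,
\begin{equation}\label{good}
\P(v\text{ is not good},\ \mathcal E_v^c\mid\omega_y)\le\eps^{1/5}.
\end{equation}
For the first condition this is Markov's inequality: the pairs in $Y_v\times Y_v$ with shifted $m'\le b-3\delta$ have mean measure at most $2\sqrt\eps$. For the second it is Chebyshev's inequality: the overlap has mean at least $cp^{10}$ and variance $O(\eps)$.

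\emph{The event.} Let $\mathcal A(y,\rho)$ be the event that $\omega_y$ is regular, all sites with $|v|\le\L\rho$ are good, and $y\in\mathcal C_0$. At most $p^{-13}$ vectors of $v_0\Z^2$ lie in this range. If \eqref{most} holds and $0$ is good, then $y\in\mathcal C_0$. So (i) follows from \eqref{reg}, \eqref{good} and a union bound.

For (ii), condition on a regular $\omega_y$ and tile the $(e_1,e_2)$-plane by squares of side $100\rho$. Call a square bad if it contains a site that is not good. Apart from a bounded number of squares near the origin, each is bad with probability at most $p$, and non-adjacent squares are independent. By the Peierls estimate, outside a negligible event no $*$-connected chain of bad squares crosses the rectangle $[0,3\exp(N^{20})]\times[-\L\rho/2,\L\rho/2]$ from top to bottom. The remaining squares then cross it from left to right. On $\mathcal A(y,\rho)$ this crossing is joined to the site $0$ through good sites. The components $\mathcal C_v$ along it give the required path.
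\end{proof}

\subsection{Induction on the volume}\label{induct}
Fix $a_0$, and put $b_i=a_0-i\delta$ for $i=1,2,3$. We use the events $\mathcal A(y,\rho)$ for the level $b=b_3-w$.

\begin{definition}
A point $x$ is \emph{$r$-anchored} if $C_{b_3-w}(x;B(x,r))$ contains a point $y\in\Gamma$ such that $\mathcal A(y,\rho)$ holds for some power of two $\rho\ge e^N$ with $B(y,\L^2\rho)\subset B(x,r)$.
\end{definition}

This event depends only on blocks meeting $B(x,2r)$. It passes along connections: if $z$ is $r$-anchored, $B(z,r)\subset B(x,r')$, and $x\lr_{b_3}z$ in $B(x,r')$, then $x$ is $r'$-anchored. Applying Proposition \ref{anchor}(i) to a net point next to $x$, with $\rho\in[2u,4u]$, gives
\begin{equation}\label{heavy}
\P\big(V_{b_3}(x,u)\ge pu^k,\ x\text{ is not }\L^3u\text{-anchored}\big)\le2p\qquad(e^N\le u\le e^{3N/2}).
\end{equation}

Let $\mathcal P(r,n,a)$ be the statement that for every $x\in X$ the event
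\[\{x\lr_a\partial B(x,r),\quad V_{a-8w}(x,r)<n,\quad x\text{ is not }r\text{-anchored}\}\]
is negligible.

\begin{proposition}\label{step}
Let $e^N\le r\le e^{1.2N}$, $n\ge1$ and $a_0-\delta/10\le a\le a_0$. Then $\mathcal P(r,n,a)$ implies $\mathcal P(K^8r,nG,a+8w)$. The constant in the word ``negligible'' in the conclusion comes from Proposition \ref{hub} alone, so it does not deteriorate under iteration.
\end{proposition}

\begin{proof}
Call $z$ \emph{big} if $V_{b_1}(z,4r)\ge nG^2$.

\medskip\noindent\textbf{Step 1: lowering the level increases the volume.} Let
\[E_1(z)=\{z\lr_{a+w}\partial B(z,4r),\ z\text{ is not big},\ z\text{ is not }Kr\text{-anchored}\}.\]
We show that $\P(E_1(z))\le1/G$. For $y$ in the annulus $r\le\|y-z\|\le4r$, define
\[A_y=\{z\lr_{a-8w}y\text{ in }B(z,4r),\ \ V_{b_1}(z,4r)<nG^2,\ \ V_{b_3}(z,16r)<p(16r)^k\}.\]
On $E_1(z)\cap\Rg$, some net point $x$ at distance about $5r/2$ from $z$ is joined to $z$ at level $a$ in $B(z,4r)$. It reaches $\partial B(x,r)$ and is not $r$-anchored. Apply $\mathcal P(r,n,a)$ to all such net points, and apply \eqref{heavy} to $z$. Outside an event of probability $3p$, we find that $E_1(z)$ forces $A_y$ to hold for a set of $y$ of volume at least $n$. So
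\[\P(E_1(z))\le3p+\frac1n\int\P(A_y)\,dy.\]

A Cameron--Martin shift of norm at most $\delta/4$ has supremum at most $\delta/4$. With $a'=a-8w-\delta/4$, every such shift carries $A_y$ into
\[A_y'=\{z\lr_{a'}y\text{ in }B(z,4r),\ \ V_{a'}(z,4r)<nG^2,\ \ V_{a'-w}(z,16r)<p(16r)^k\}.\]
By definition $\int\P(A_y')\,dy\le nG^2$, and Proposition \ref{two} gives $\P(A_y')\le p^{1/7}$. Write $\P(A_y')=\P(\zeta>u)$ with $\zeta$ standard normal, so that $u\ge cN^{0.2}$. The Gaussian isoperimetric inequality \cite{Bo} gives
\[\P(A_y)\le\P(\zeta>u+\delta/4)\le e^{-u\delta/4}\,\P(A_y').\]
Therefore $\P(E_1(z))\le3p+G^2e^{-cN^{0.19}}\le1/G$.

\medskip\noindent\textbf{Step 2: finding two typical points.} Put $t=K^2r$, $s=K^4r$ and
\[E_2(x)=\{x\lr_{a+5w}\partial B(x,s),\ \ V_a(x,4s)<nG,\ \ x\text{ is not }Ks\text{-anchored}\}.\]
In this step and the next we show that
\begin{equation}\label{E2}
\P(E_2(x_0))\le G^{-1/5}\quad\text{for every }x_0\in X.
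\end{equation}
The probability is the same for all $x$ in $\mathcal X=x_0+(\L\Z^k\cap[0,s]^k)$. Set $D=B(x_0,2ks)$, $D'=B(x_0,18ks)$ and $n_*=p(20ks)^k$. For $z,z'\in D$ with $\|z-z'\|\ge s/3k$, let
\[A(z,z')=\{z\lr_{b_2}z'\text{ in }D,\ \ |C_{b_2-w}(z;D')|<n_*\}.\]
By Proposition \ref{two} with $\rho=4ks$, this event has probability at most $p^{1/7}$.

Tile $X$ by boxes of horizontal side $Kr$. Let $U(z)$ be the set of blocks within distance $Kr$ of the tile containing $z$. These blocks determine whether $z$ is big. Put $\eta=p^{1/21}$ and
\[\psi(z,z')=\P\big(A(z,z')\mid U(z)\cup U(z')\big),\qquad q(z,z')=\P\big(\psi(z,z')>\eta\mid U(z')\big),\]
where we condition on the indicated blocks. Two applications of Markov's inequality give $\P(q(z,z')>\eta)\le\eta$. Call $(z,z')$ \emph{typical} if $\|z-z'\|\ge s/3k$, both points are big, and $\psi(z,z')\le\eta$. We claim that, outside a negligible event,
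\begin{equation}\label{pair}
E_2(x)\text{ implies that }C_{a+w}(x;B(x,s))\text{ contains a typical pair.}
\end{equation}

A path from $x$ to $\partial B(x,s)$ has extent at least $s/k$ in some horizontal coordinate, say the first. Choose $\sigma^-<\sigma^+$ in $t\Z$ within this extent, at least $s/3k$ apart and at least $Kt$ from its ends. Let
\[D^-=B(x,s)\cap\{y_1\le\sigma^-\},\qquad D^+=B(x,s)\cap\{y_1\ge\sigma^+\}.\]
On $\Rg$ there are points $x^\pm$, in fixed nets of the sections $B(x,s)\cap\{y_1=\sigma^\pm\}$, that are joined at level $a+4w$ both to $x$ in $B(x,s)$ and to $\{y_1=\sigma^\pm\pm Kt\}$ in $D^\pm$. There are at most $e^{CN}$ choices of these data, so we may treat them as fixed.

Let $Z_i^-$ and $Z_j^+$ be the points given by Proposition \ref{hub} on the two sides. The blocks involved on the left are disjoint from those involved on the right. Condition on the left, and apply the proposition on the right to the events
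\[E_1(z')\cup\bigcup_i\{q(Z_i^-,z')>\eta\}.\]
Their probability is at most $1/G+K\eta\le\lambda/2$. We obtain a point $z'=Z_j^+$, joined to $x^+$ at level $a+w$, at which this event fails.

Next condition on the right. For each $j$, put $z'=Z_j^+$ and apply the proposition on the left to the events
\[E_1(z)\cup\{q(z,z')\le\eta,\ \psi(z,z')>\eta\},\]
whose conditional probability is at most $1/G+\eta$. Take a union bound over $j$. For the point $z'$ found above, we obtain $z=Z_i^-$, joined to $x^-$ at level $a+w$, such that $E_1(z)$ fails and $\psi(z,z')\le\eta$.

Both $z$ and $z'$ are connected to distance $t>4r$ at level $a+w$. Neither is $Kr$-anchored, since $x$ is not $Ks$-anchored. As $E_1$ fails at both, both are big. This proves \eqref{pair}.

\medskip\noindent\textbf{Step 3: resampling the component.} Fix an ordered pair of tiles that could contain the pair in \eqref{pair}. There are at most $\L^C$ choices. Let $E_x$ be the event that
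\begin{itemize}
\item $\Rg$ holds, $V_a(x,4s)<nG$ and $|C_{b_3}(x;D')|<n_*$;
\item $C_{a+w}(x;B(x,s))$ contains a typical pair lying in these tiles.
\end{itemize}
By \eqref{pair} and \eqref{heavy}, the bound \eqref{E2} will follow from
\begin{equation}\label{avg}
\frac1{\#\mathcal X}\sum_{x\in\mathcal X}\P(E_x)\le2G^{-1/4}.
\end{equation}

Freeze the blocks within distance $Kr$ of the two tiles, and let $\G$ be the resulting $\sigma$-algebra. It determines $g$ on the set $O\subset D$ of points within $4r$ of the tiles. Choose rational points $z_1,\dots,z_P$, one in each component of $\{g>b_1\}\cap O$ of volume at least $nG^2$. Every big point of the tiles lies in one of these components, and
\begin{equation}\label{P}
P\le\L^Cs^k/(nG^2).
\end{equation}

Let $\Theta(z)=\sup\{b:|C_b(z;D')|\ge n_*\}$. Let $\Phi$ be the vector of all $\Theta(z_i)$ and all $T(z_i,z_j;D)$ with $i\ne j$, each truncated to the interval $[b_3,b_1]$. Let $\mathsf k(b)$ be the number of classes into which connection at level $b$ in $D$ divides $z_1,\dots,z_P$. A point where the field is at most $b$ forms a class by itself. Put
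\[\Psi=\sum_i\Theta(z_i)-\int_{b_3}^{b_1}\mathsf k(b)\,db .\]
If raising the field raises a truncated $T(z_i,z_j;D)$ across an interval of levels, then $\mathsf k$ drops by at least one throughout that interval. So $(\Phi,\Psi)$ satisfies the hypothesis of Proposition \ref{osss}. Adding a constant $u>0$ to the field raises $\Psi$ by at most $2Pu$. Hence $\mu_\Psi$ has mass at most $2P$.

For $x\in\mathcal X$ use the following algorithm, and call its queried set $S_x$. Explore $C_{a+w}(x;B(x,s))$, but abandon the exploration as soon as the conditional probability of $E_x$, given $\G$ and the answers so far, is below $G^{-1/4}$. If the exploration finishes and contains a typical pair in the two tiles, output one such pair. The stopping rule gives
\[\P(E_x,\text{ abandoned})\le G^{-1/4},\qquad\P(Q\in S_x\mid\G)\le G^{1/4}\,\P(Q\in S_x,\ E_x\mid\G).\]

In every configuration, at most $\L^CnG$ points $x\in\mathcal X$ satisfy both $E_x$ and $Q\in S_x$. Indeed, each such $x$ is joined at level $a$ in $B(x,s+1)$ to one of the $\L^C$ points of $\Gamma$ near $Q$. If $x$ and $x'$ are joined to the same point, then $C_a(x;B(x,4s))$ contains the $\L^{-2}$-neighbourhood of $x'$ in $X$. These neighbourhoods are disjoint, and the component has volume less than $nG$. Consequently
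\[\frac1{\#\mathcal X}\sum_x\P(Q\in S_x\mid\G)\le\L^CnG^{5/4}s^{-k}\quad\text{for every }Q.\]
By Proposition \ref{osss}, \eqref{P} and Markov's inequality,
\[\frac1{\#\mathcal X}\sum_x\P\big(\|\Phi(g)-\Phi(g^{S_x})\|_\infty\ge\delta/2\big)\le\L^CG^{-3/4}.\]

Suppose that $E_x$ holds and the exploration is not abandoned. It then outputs a typical pair $(z,z')$. Let $z_i,z_j$ represent their components in $\{g>b_1\}\cap O$; these components are the same for $g^{S_x}$. For the field $g$ we have $T(z_i,z_j;D)\ge b_1$ and $\Theta(z_i)\le b_3$. If $\Phi$ changes by less than $\delta/2$, it follows that $A(z,z')$ holds for $g^{S_x}$. But given $\G$, the field $g^{S_x}$ is independent of the output, and $\psi(z,z')\le\eta$. So this last case has probability at most $\eta$.

Thus the left side of \eqref{avg} is at most $G^{-1/4}+\L^CG^{-3/4}+\eta$. This proves \eqref{avg} and \eqref{E2}.

\medskip\noindent\textbf{Step 4: making the error negligible.} Put $r'=K^4s=K^8r$. Apply Proposition \ref{hub} in each of the $2k$ directions, with domain $B(x,r'/2)$, with $K^2s$ in place of $t$, and with the events $E_2(z)$. This is allowed by \eqref{E2}. Outside a negligible event, $x\lr_{a+8w}\partial B(x,r')$ implies that $x$ is joined in $B(x,r'/2)$, at level $a+5w$, to a point $z$ with $\|z-x\|>s$ at which $E_2(z)$ fails. So either $V_a(z,4s)\ge nG$ or $z$ is $Ks$-anchored. Hence either $V_a(x,r')\ge nG$ or $x$ is $r'$-anchored.
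\end{proof}

\subsection{Proof of Theorem \ref{tube}}
Let $j=\lceil3dN^{0.85}\rceil$, so that $8wj\le\delta/10$. The statement $\mathcal P(e^N,1,a_0-8wj)$ holds, because on $\Rg$ a path of diameter $e^N$ thickens to a set of volume at least $1$. Apply Proposition \ref{step} $j$ times. All scales remain admissible, since
\[r_*:=e^NK^{8j}=\exp(N+O(N^{0.95})).\]
We obtain $\mathcal P(r_*,G^j,a_0)$. Now $G^j\ge e^{3dN}$ exceeds the volume of $B(x,r_*)$. So outside a negligible event, $x\lr_{a_0}\partial B(x,e^{2N})$ forces $x$ to be $r_*$-anchored. Apply Proposition \ref{anchor}(ii) to each of the at most $e^{CN}$ possible pairs $(y,\rho)$. The resulting path lies in the required tube, at level $b_3-w-4\delta\ge a_0-8\delta$. \qed

\section{Uniqueness of the unbounded component}
We return to the field $f$.

\subsection{Trifurcations and shifts}
The counting part of the Burton--Keane argument needs no finite energy. For smooth stationary Gaussian fields with non-degenerate gradient, it is carried out in \cite[Lemma 2.1 and the proof of Proposition 3.2]{Se2}. It gives the following.

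\begin{proposition}\label{trif}
Fix $b\in\R$. Almost surely, there is no component $\mathcal C$ of $\{f\ge b\}$ and ball $B$ such that $\mathcal C\setminus B$ has three or more unbounded components.
\end{proposition}

Let $\mathcal H$ be the countable set of rational linear combinations of the functions $\kappa(\cdot-y)$ with $y\in\mathbb Q^d$. Every $h\in\mathcal H$ tends to $0$ at infinity. By the Cameron--Martin theorem, $f+h$ and $f$ have equivalent laws.

\subsection{Approximation on paths in a cone}
Approximation by Helmholtz solutions through duality and Rellich's lemma is classical for compact sets; see \cite{KSS} for an application to positivity. The continuation from travelling to evanescent waves used below is the mechanism of the Rellich theorem for conical domains in \cite{BFHT}. Write $x=(x_1,x')$.

\begin{proposition}\label{runge}
Let $E$ be a locally finite union of closed segments, contained in a cone $\{x_1\ge|x'|-M\}$. Then $\mathcal H$ is dense in $C_0(E)$.
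\end{proposition}
\begin{proof}
By Hahn--Banach, it suffices to show that a finite signed measure $\mu$ on $E$ with $\kappa*\mu=0$ vanishes. The continuous function $\hat\mu$ vanishes on the support of the spectral measure. By \eqref{A}, that support contains a sphere of positive radius. After a translation and a dilation, we may assume that $M=0$ and that $\hat\mu=0$ on the unit sphere.

For a unit vector $e\in\R^{d-1}$ let
\[\phi(\theta)=\int\exp\big(i\,(x_1\sin\theta+(e\cdot x')\cos\theta)\big)\,d\mu(x).\]
Let $\theta=u+iv$ with $|u|\le\pi/4$ and $v\ge0$. The phase has imaginary part $\sinh v\,(x_1\cos u-(e\cdot x')\sin u)$, which is nonnegative on $E$. So $\phi$ is continuous on this half-strip and holomorphic inside it. It vanishes when $v=0$, hence identically. Using both real and purely imaginary $\theta$, we obtain
\[\int e^{i\xi\cdot x'+i\gamma(\xi)x_1}\,d\mu(x)=0\quad\text{for all }\xi\in\R^{d-1},\]
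where $\gamma(\xi)=\sqrt{1-|\xi|^2}$ for $|\xi|\le1$, and $\gamma(\xi)=i\sqrt{|\xi|^2-1}$ otherwise.

The outgoing fundamental solution of $-\Delta-1$ has the Weyl representation
\[\mathcal K(x)=\frac{i}{2(2\pi)^{d-1}}\int e^{i\xi\cdot x'+i\gamma(\xi)|x_1|}\frac{d\xi}{\gamma(\xi)}\qquad(x_1\ne0).\]
By Fubini's theorem, $U=\mathcal K*\mu$ vanishes on $\{x_1<0\}$. The function $U$ is locally integrable and satisfies $(-\Delta-1)U=\mu$, so it is real analytic off $E$. Since $d\ge3$, the complement of $E$ is connected. Thus $U=0$ almost everywhere, and $\mu=0$.
\end{proof}

\subsection{Proof of Theorem \ref{uniq}}
Fix $\ell$. A \emph{ray} is a polygonal path that tends to infinity, lies in some cone $\{x_1\ge|x'|-M\}$, and along which $\liminf f>\ell$. Two rays are \emph{separated} if for every $b>\ell$ there is a ball $B$ such that no component of $\{f>b\}\setminus B$ contains tails of both. Rays in different components of $\{f>\ell\}$ are separated. Neither notion changes when a function tending to $0$ at infinity is added to $f$.

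\emph{Every robust component a.s. contains a ray.} Apply Theorem \ref{slab} at all rational points $x$. Each robust component then contains an unbounded connected subset of $\{f>b\}\cap(x+W_H)$, for some $b>\ell$, $x$ and $H$. Take a locally finite cover of $\R^d$ by open balls of radius at most $1$, on each of which $f$ oscillates by less than $(b-\ell)/2$. The balls meeting that subset form an infinite, connected, locally finite graph. Choose an infinite self-avoiding path in this graph, and join consecutive centres.

\emph{Finitely many rays can be joined.} Take tails on which $f\ge\ell+3u$, for some $u>0$. Join their starting points by segments, and call the union $E$. There is a nonnegative compactly supported continuous function on $E$ whose sum with $f$ is at least $\ell+3u$. By Proposition \ref{runge}, there is $h\in\mathcal H$ with $f+h\ge\ell+2u$ on all of $E$.

\emph{There are a.s. no three pairwise separated rays.} Otherwise, join three of them. For rational $b\in(\ell,\ell+2u)$, the component of $\{f+h\ge b\}$ containing $E$ has at least three unbounded components outside a large ball. There are countably many pairs $(h,b)$, so for one of them this has positive probability. Since $f+h$ and $f$ have equivalent laws, this contradicts Proposition \ref{trif}.

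By ergodicity, the number of robust components is a.s. constant, and we have shown that it is at most $2$. Suppose that it equals $2$, and join a ray of one component to a ray of the other. For some fixed $h\in\mathcal H$, with positive probability one component of $\{f+h>\ell\}$ contains two separated rays. But $f+h$ also has two robust components a.s. The other one contains a third ray, separated from both. This is impossible, so there is at most one robust component.

Now suppose that $\ell$ is not an atom of the law of $T(0,\infty)$. Every unbounded component of $\{f>\ell\}$ contains a rational point $x$ with $T(x,\infty)\ge\ell$. Almost surely the inequality is strict, so the component is robust. Hence there is at most one unbounded component.

Finally, suppose that $-\ell$ is not an atom either. By symmetry, $\{f<\ell\}$ also has at most one unbounded component. Almost surely $\ell$ is a regular value of $f$. Each unbounded component of $\{f=\ell\}$ is then a properly embedded hypersurface, which separates $\R^d$ and borders the unbounded components of both $\{f>\ell\}$ and $\{f<\ell\}$. As in \cite[Corollary 1.2]{Se2}, a second such hypersurface would join the two sides of the first. So there is at most one. The law of $T(0,\infty)$ has countably many atoms, and the proof is complete. \qed

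\end{document}
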